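\documentclass[12pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\title[Exactness and proper $\ell^p$ cocycles]{Exactness of groups with a proper $\ell^p$ cocycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\ed}{\mathrm{e}}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\providecommand{\abs}[1]{\lvert #1 \rvert}
\providecommand{\nor}[1]{\lVert #1 \rVert}

\begin{document}

\begin{abstract}
A countable group is shown to be exact, and in fact bi-exact, if it has a proper cocycle into a unitary representation with $\ell^p$ matrix coefficients, or into a multiple of the regular representation on $\ell^p$, for some $1<p<\infty$. In contrast with the compression criterion of Guentner and Kaminker \cite{GK}, no rate of growth is required of the cocycle.
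\end{abstract}

\maketitle

\section*{Introduction}

Ozawa's theorem \cite{OzSolid} that the factors of ICC hyperbolic groups are solid depends on two properties of these groups. One is exactness, and the other is a weak form of negative curvature. Together they make up the following notion.

\begin{defn}[Ozawa, cf.\ Chapter 15 of \cite{BO}]\label{def:biexact}
A countable group $\G$ is \textit{bi-exact} if it is exact and there is a map $\eta:\G\to\operatorname{Prob}(\G)$ such that $\nor{\eta(sgt)-s\eta(g)}_1\to 0$ as $g\to\infty$, for all $s,t\in\G$.
\end{defn}

\noindent Proper cocycles are a natural source of the second property. Peterson \cite{Peterson} proved solidity from a proper cocycle into a tempered representation. By \cite{CS} and \cite{PV}, a group with such a cocycle is bi-exact \textit{provided that it is exact}. Proper cocycles into representations with $\ell^p$ matrix coefficients were used by Sinclair \cite{Sinclair} to prove strong solidity, under an approximation hypothesis which again implies exactness. This leaves the problem of whether such a cocycle forces exactness by itself.

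Some restriction on the cocycle is necessary. Osajda \cite{Osajda}, building on his work with Arzhantseva \cite{AO}, constructed non-exact groups which act properly on CAT(0) cube complexes, hence on Hilbert spaces. The positive results known to us ask for geometric control. Guentner and Kaminker \cite{GK} need an embedding into Hilbert space with compression exponent greater than $1/2$, while Campbell and Niblo \cite{CN} need a cube complex of finite dimension. We prove that integrability of the linear part can replace any such control.

\begin{thm}\label{thm:main1}
Let $\G$ be a countable group, $\pi$ an isometric representation of $\G$ on a Banach space $E$, and $b:\G\to E$ a cocycle. Suppose that one of the following holds for some $1<p<\infty$:
\begin{enumerate}
\item[(a)] $\pi$ is a unitary $\ell^p$ representation (Definition \ref{def:lp});
\item[(b)] $\pi$ is left translation on $E=\ell^p(\G;Z)$, where $Z$ is any Banach space;
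\item[(c)] $g\mapsto\ip{\pi(g)b(s)}{w}$ is in $\ell^p(\G)$ for all $s\in\G$ and $w\in E^*$.
\end{enumerate}
If $b$ is proper, then $\G$ is exact, and in cases {\rm(a)} and {\rm(b)} it is bi-exact. More generally, $\G$ is exact if for every $R$ the set $\{g:\nor{b(g)}\leq R\}$ is covered by finitely many cosets of exact subgroups.
\end{thm}

This follows from a rigidity property of non-exact groups. We write $p^*=\max\{p,\,p/(p-1)\}$.

\begin{thm}\label{thm:main2}
Let $\G$ be a non-exact group with a finite symmetric generating set $S$. There are $\rho\in(0,1)$ and probability measures $\mu_r$, supported on the balls of radius $r\geq1$, such that
\[\mu_r(gH)\leq\rho^r\quad\text{for every $g\in\G$ and every exact subgroup $H<\G$,}\]
and such that every cocycle as in {\rm(a)}, {\rm(b)} or {\rm(c)} satisfies, respectively,
\[
\nor{b}_{L^2(\mu_r)}\leq\frac{m}{\sqrt{1-\theta}},\qquad
\nor{b}_{L^p(\mu_r)}\leq\frac{m}{1-\theta},\qquad
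\nor{b}_{L^\infty(\mu_r)}\leq\frac{K}{1-\theta}
\]
for all $r$. Here $\theta=\rho^{2/p^*}$, $m=\max_{s\in S}\nor{b(s)}$, and $K$ is the supremum of $\nor{\ip{\pi(\cdot)b(s)}{w}}_p$ over $s\in S$ and $\nor{w}\leq1$.
\end{thm}

\noindent The constant $K$ is finite by the closed graph theorem. Neither $\rho$ nor the measures $\mu_r$ depend on $p$, $\pi$ or $b$.

Proper cocycles of type (a) exist for amenable groups \cite{BCV} and for lattices in $\SO(n,1)$ and $\SU(n,1)$ \cite{Shalom}. Proper cocycles of type (b) exist for all hyperbolic groups, by a theorem of Yu \cite{Yu}. Theorem \ref{thm:main1} thus shows that an action of the kind constructed by Yu already implies bi-exactness, and hence solidity of $L\G$ \cite{OzSolid,BO}, with no appeal to hyperbolic geometry.

The theorem fails under the obvious weakenings of its hypotheses. Osajda's groups have the Haagerup property, so they have proper cocycles into representations with $c_0$ coefficients \cite{CCJJV}. They also have proper cocycles into $\ell^p(X)$, where $X$ is the set of half-spaces of the cube complex, so in (b) one cannot replace $\G$ by an arbitrary $\G$-set. Finally, the exponent must remain bounded, since every countable group acts properly on an $\ell^2$-sum of spaces $\ell^{p_n}(\G)$ with $p_n\to\infty$ \cite{BG}.

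We start from a theorem of Elek \cite{Elek}, by which the Cayley graph of a non-exact group contains finite subgraphs where all small sets expand. Averaging a cocycle along the random walk on such a subgraph moves it by a bounded amount. It is then enough to show that the averaged cocycle is nearly constant.

Expansion of small sets cannot give this, because the subgraphs may look locally like trees, and trees carry many harmonic cocycles. We therefore pass to smaller subgraphs in which sets of \textit{every} size expand up to a logarithmic loss, as in the sublinear expanders of Koml\'os and Szemer\'edi \cite{KS}. That mild expansion at all scales bounds effective resistance was observed by Alev, Anari, Lau and Oveis Gharan \cite{AALG}. Here it gives a uniform Sobolev inequality, so that the random walk flattens every scalar function of finite $q$-energy, $q<\infty$; compare Gournay's use of random walks in $\ell^p$-cohomology \cite{Gournay}. In the unitary case, a tensor power of $\pi$ provides enough such functions to compute the norm of the cocycle.

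\section{Preliminaries}

This section fixes notation and states the facts about representations and exactness on which the proofs depend.

\subsection{Representations, Cocycles and Tensor Powers}
Let $\pi$ be an isometric representation of $\G$ on a Banach space $E$. A \textit{cocycle} is a map $b:\G\to E$ with $b(gh)=b(g)+\pi(g)b(h)$, that is,
\begin{equation}\label{eq:cocycle}
b(y)-b(x)=\pi(x)b(x^{-1}y)\qquad(x,y\in\G).
\end{equation}
It is \textit{proper} if $\{g:\nor{b(g)}\leq R\}$ is finite for every $R$.

\begin{defn}\label{def:lp}
A unitary representation $\pi$ on $\HH$ is an \textit{$\ell^p$ representation} if there is a dense subspace $\HH_0\subset\HH$ such that $g\mapsto\ip{\pi(g)v}{w}$ is in $\ell^p(\G)$ for all $v,w\in\HH_0$.
\end{defn}

\noindent A representation which is strongly $\ell^p$ in the sense of \cite{Shalom} is an $\ell^{p+\e}$ representation for every $\e>0$.

The values of a cocycle need not lie in $\HH_0$. To handle them we pass to a tensor power, a device used for these representations in \cite{Shalom} and \cite{Sinclair}.

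\begin{lem}\label{lem:tensor}
Let $\pi$ be an $\ell^p$ representation and $k\geq p$ an integer.
\begin{enumerate}
\item For all $v\in\HH$ and $w\in\HH_0$, the function $g\mapsto\ip{\pi(g)v}{w}$ is in $\ell^{2k}(\G)$.
\item The representation $\pi^{\otimes k}$ is contained in a multiple of the left regular representation.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W=w_1\otimes\dots\otimes w_k$ with $w_i\in\HH_0$. By H\"older's inequality, $\varphi(g)=\ip{\pi^{\otimes k}(g)W}{W}$ is summable. The Gram matrix of the family $(\pi^{\otimes k}(g)W)_{g\in\G}$ therefore has norm at most $\nor{\varphi}_1$, and
\[(T_WV)(g)=\ip{V}{\pi^{\otimes k}(g)W}\]
defines a bounded intertwiner $T_W:\HH^{\otimes k}\to\ell^2(\G)$. Taking $W=w^{\otimes k}$ and $V=v^{\otimes k}$ gives (1). The operators $T_W$ separate points. By polar decomposition, every non-zero subrepresentation of $\pi^{\otimes k}$ thus has a non-zero subrepresentation contained in $\ell^2(\G)$, and (2) follows by maximality.
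\end{proof}

\subsection{Exactness and Property A}
We use the following standard facts; see \cite{OzExact} and Chapter 5 of \cite{BO}. A countable group is exact if and only if all of its finitely generated subgroups are. It is exact if and only if it has property A for some, equivalently any, proper left-invariant metric. Property A is invariant under coarse equivalence. For a metric space $X$ of bounded geometry it means that, given $R,\delta>0$, there are functions $\varphi_i:X\to[0,1]$ with supports of uniformly bounded diameter such that
\begin{equation}\label{eq:A}
\sum_i\varphi_i(x)^2=1\quad\text{and}\quad\sum_i\varphi_i(x)\varphi_i(y)\geq1-\delta\ \text{ if }\operatorname{dist}(x,y)\leq R.
\end{equation}

\begin{thm}[Elek, Theorem 1 of \cite{Elek}]\label{thm:elek}
Let $X$ be an infinite graph of bounded degree. Suppose that for every $\e>0$ there is $n$ such that every non-empty finite subgraph $Y$ of $X$ has a set of vertices $A$, $1\leq\abs{A}\leq n$, in which at most $\e\abs{A}$ vertices are adjacent in $Y$ to a vertex outside $A$. Then $X$ has property A.
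\end{thm}

\section{Expansion in Non-exact Groups}\label{sec:expansion}

Throughout this section $\G$ is a non-exact group with a finite symmetric generating set $S\not\ni e$. Put $d=\abs{S}$, and let $B_r$ be the ball of radius $r$. The Cayley graph has edges $\{x,xs\}$, $s\in S$, so left translations are automorphisms. Subsets of $\G$ are regarded as induced subgraphs, and $\ed(A,A')$ is the number of edges between disjoint sets $A$ and $A'$. For a function $h$ on a graph, $\nor{\nabla h}_q$ is the $\ell^q$ norm of $\abs{h(x)-h(y)}$ over the edges of that graph.

\begin{thm}[Compare with \cite{KS}]\label{thm:expanders}
There are $\e\in(0,1)$ and finite sets $\Theta_n\subset\G$ with $\abs{\Theta_n}>n$ such that, for every non-empty $A\subset\Theta_n$,
\begin{align}
\ed(A,\Theta_n\setminus A)&\geq\e\abs{A}&&\text{if }\abs{A}\leq n,\label{eq:small}\\
\ed(A,\Theta_n\setminus A)&\geq\frac{\e\abs{A}}{(\log_2 4\abs{A})^2}&&\text{if }\abs{A}\leq\abs{\Theta_n}/2.\label{eq:large}
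\end{align}
\end{thm}

\begin{proof}
By Theorem \ref{thm:elek} there is $\e\in(0,1)$ with the following property: for each $n$, some non-empty finite set $Y\subset\G$ satisfies $\ed(A,Y\setminus A)\geq4\e\abs{A}$ for all $A\subset Y$ with $\abs{A}\leq n$. For $t\geq1$ and non-empty $A\subset Y$ put
\[\alpha(t)=\frac{2\e}{\log_2 2t},\qquad \Phi(A)=\frac{\ed(A,Y\setminus A)}{\abs{A}}-\alpha(\abs{A}).\]
Let $\Theta=\Theta_n$ minimize $\Phi$. Then $\Phi(\Theta)\leq\Phi(Y)<0$, whereas $\Phi(A)\geq2\e$ if $\abs{A}\leq n$. Hence $\abs{\Theta}>n$.

If $\Theta$ is the disjoint union of non-empty sets $A$ and $A'$, then
\[\ed(A,Y\setminus A)+\ed(A',Y\setminus A')=\ed(\Theta,Y\setminus\Theta)+2\ed(A,A'),\]
which we rewrite as
\[2\ed(A,A')=\sum_{D\in\{A,A'\}}\abs{D}\Big(\big[\Phi(D)-\Phi(\Theta)\big]+\big[\alpha(\abs{D})-\alpha(\abs{\Theta})\big]\Big).\]
All four square brackets are non-negative. If $\abs{A}\leq n$, then $\Phi(A)-\Phi(\Theta)\geq2\e$, which gives \eqref{eq:small}. If $\abs{A}\leq\abs{\Theta}/2$, then
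\[\alpha(\abs{A})-\alpha(\abs{\Theta})\geq\alpha(\abs{A})-\alpha(2\abs{A})\geq\frac{2\e}{(\log_24\abs{A})^2},\]
which gives \eqref{eq:large}.
\end{proof}

We fix these sets. The lazy random walk on $\Theta_n$ is the operator
\[P_nf(x)=f(x)+\frac1{2d}\sum_{s\in S:\ xs\in\Theta_n}\big(f(xs)-f(x)\big),\]
which we apply to vector-valued functions as well. Its matrix is symmetric and stochastic, with diagonal entries at least $1/2$. Thus $0\leq P_n\leq1$ on $\ell^2(\Theta_n)$, and
\begin{equation}\label{eq:dirichlet}
\ip{(1-P_n)f}{f}=\frac{1}{2d}\nor{\nabla f}_2^2.
\end{equation}
Set $\rho=1-\e^2/(4d^2)$.

\begin{lem}\label{lem:decay}
If $A\subset\Theta_n$ and $\abs{A}\leq n$, then $1_AP_n1_A$ has norm at most $\rho$ on $\ell^2(\Theta_n)$. If $1<q<\infty$ and $f$ is a scalar function on $\Theta_n$ with $\abs{\operatorname{supp}f}\,\abs{B_j}\leq n$, then
\[\nor{P_n^jf}_q\leq\rho^{2j/q^*}\nor{f}_q.\]
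\end{lem}

\begin{proof}
The first assertion is Cheeger's inequality. Indeed, let $f$ be supported in $A$. Applying \eqref{eq:small} to the level sets of $\abs{f}^2$, and then the Cauchy--Schwarz inequality, we get
\[\e\nor{f}_2^2\leq\nor{\nabla\abs{f}^2}_1\leq\sqrt{2d}\,\nor{\nabla f}_2\nor{f}_2.\]
By \eqref{eq:dirichlet}, $0\leq\ip{P_nf}{f}\leq\rho\nor{f}_2^2$.

The operator $1_AP_n1_A$ is also a contraction on $\ell^1$ and $\ell^\infty$. By the Riesz--Thorin theorem its norm on $\ell^q$ is at most $\rho^{2/q^*}$. For the second assertion take $A=\Theta_n\cap(\operatorname{supp}f)B_j$, so that $P_n^jf=(1_AP_n1_A)^jf$.
\end{proof}

The next lemma is the only place where \eqref{eq:large} is used. Its proof is the classical passage from isoperimetric to Sobolev inequalities, cf.\ \cite{Varopoulos}.

\begin{lem}\label{lem:sobolev}
For each $2\leq q<\infty$ there is $C_q$, independent of $n$, such that every scalar function $h$ on $\Theta_n$ satisfies $\nor{h-c}_{2q}\leq C_q\nor{\nabla h}_q$ for some constant $c$. Consequently, if $n\geq\abs{B_N}$, then
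\begin{equation}\label{eq:flat}
\abs{P_n^Nh(x)-P_n^Nh(y)}\leq2C_q\,\rho^{N/q}\nor{\nabla h}_q\qquad(x,y\in\Theta_n).
\end{equation}
\end{lem}

\begin{proof}
Let $a=2q/(2q-1)$ be the exponent conjugate to $2q$. By \eqref{eq:large} there is $\kappa>0$, depending only on $\e$ and $q$, such that $\ed(A,\Theta_n\setminus A)\geq\kappa\abs{A}^{1/a}$ whenever $\abs{A}\leq\abs{\Theta_n}/2$. If $f\geq0$ is supported on at most half of $\Theta_n$, then Minkowski's inequality and the coarea formula give
\[\nor{f}_a\leq\int_0^\infty\abs{\{f>t\}}^{1/a}\,dt\leq\kappa^{-1}\nor{\nabla f}_1.\]

We may assume that $h$ is real. Let $c$ be a median of $h$, let $u$ be the positive or the negative part of $h-c$, and take $f=u^{2q-1}$. Then
\[\abs{f(x)-f(y)}\leq(2q-1)\abs{h(x)-h(y)}\max\{u(x),u(y)\}^{2q-2}.\]
H\"older's inequality with exponents $q$ and $q/(q-1)$ yields
\[\nor{u}_{2q}^{2q-1}=\nor{f}_a\leq\kappa^{-1}(2q-1)\,d\,\nor{\nabla h}_q\nor{u}_{2q}^{2q-2}.\]
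This proves the first assertion. For the second, $a^*=2q$, so Lemma \ref{lem:decay} gives
\[\abs{P_n^Nh(x)-c}\leq\nor{P_n^N\delta_x}_a\nor{h-c}_{2q}\leq C_q\,\rho^{N/q}\nor{\nabla h}_q.\qedhere\]
\end{proof}

Fix a free ultrafilter $\omega$ on $\mathbb N$ and define
\begin{equation}\label{eq:mu}
\mu_r(g)=\lim_{n\to\omega}\frac1{\abs{\Theta_n}}\sum_{\substack{x,y\in\Theta_n\\ x^{-1}y=g}}P_n^r(x,y).
\end{equation}
As a limit of probability measures on the finite set $B_r$, this is a probability measure on $B_r$.

\begin{lem}\label{lem:cosets}
If $H<\G$ is exact, then $\mu_r(gH)\leq\rho^r$ for all $g\in\G$.
\end{lem}

\begin{proof}
The subspace $HB_r\subset\G$ is coarsely equivalent to $H$, so it has property A. Fix $\delta\in(0,1)$ and choose functions $\varphi_i$ on it satisfying \eqref{eq:A} with $R=1$. By left translation we obtain such functions on $CB_r$ for every coset $C\in\G/H$. For $n$ large, independently of $C$, all their supports have at most $n$ points.

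Put $A_C=\Theta_n\cap CB_r$. If $f\geq0$ is supported in $A_C$, then by \eqref{eq:A} and Lemma \ref{lem:decay},
\[(1-\delta)\ip{P_nf}{f}\leq\sum_i\ip{P_n(\varphi_if)}{\varphi_if}\leq\rho\nor{f}_2^2.\]
The matrix $1_{A_C}P_n1_{A_C}$ is symmetric with non-negative entries, so its norm is at most $\rho'=\rho/(1-\delta)$.

A path of length $r$ in $\Theta_n$ which starts in $C$ stays in $A_C$. Moreover, $x^{-1}y\in gH$ if and only if $y$ and $xg$ lie in the same coset $C$. Hence
\begin{align*}
\sum_{x^{-1}y\in gH}P_n^r(x,y)&=\sum_{C}\ip{P_n^r1_{\Theta_n\cap C}}{1_{\Theta_n\cap Cg^{-1}}}\\
&\leq(\rho')^r\sum_C\abs{\Theta_n\cap C}^{1/2}\abs{\Theta_n\cap Cg^{-1}}^{1/2}\leq(\rho')^r\abs{\Theta_n}.
\end{align*}
Divide by $\abs{\Theta_n}$, and let $n\to\omega$ and then $\delta\to0$.
\end{proof}

\section{Proofs of Main Theorems}

We keep the notation of Section \ref{sec:expansion}. Let $b:\G\to E$ be a cocycle for an isometric representation $\pi$. Its restriction to $\Theta_n$ is again written $b$. For $F:\Theta_n\to E$ and $1\leq t<\infty$ we use the normalized norms
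\[\nor{F}_{t,n}=\Big(\frac1{\abs{\Theta_n}}\sum_{x\in\Theta_n}\nor{F(x)}^t\Big)^{1/t},\]
for which $P_n$ is a contraction. Call $w\in E^*$ a \textit{Dirichlet functional} if the function $h_w(x)=\ip{b(x)}{w}$ on $\G$ satisfies $\nor{\nabla h_w}_q<\infty$ for some $q<\infty$. By \eqref{eq:cocycle}, this says that $x\mapsto\ip{\pi(x)b(s)}{w}$ is in $\ell^q(\G)$ for each $s\in S$.

All three estimates in Theorem \ref{thm:main2} come from the following one.

\begin{thm}\label{thm:general}
Suppose that for every $v\in E$, the norm $\nor{v}$ is the supremum of $\abs{\ip{v}{w}}$ over Dirichlet functionals with $\nor{w}\leq1$. Then for all $r$ and all $1\leq t<\infty$,
\[\nor{b}_{L^t(\mu_r)}\leq2\sup_N\lim_{n\to\omega}\nor{b-P_n^Nb}_{t,n}.\]
\end{thm}

\begin{proof}
Fix $r$ and $\delta>0$. For each $g\in B_r$ choose a Dirichlet functional $w_g$ with $\nor{w_g}\leq1$ and $\abs{\ip{b(g)}{w_g}}\geq\nor{b(g)}-\delta$. Since $B_r$ is finite, there are $q\geq2$ and $N$ such that
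\[2C_q\,\rho^{N/q}\nor{\nabla h_{w_g}}_q\leq\delta\qquad\text{for all }g\in B_r.\]

Let $n\geq\abs{B_N}$ and write $F=b-P_n^Nb$. Take $x,y\in\Theta_n$ with $g=x^{-1}y\in B_r$. By \eqref{eq:cocycle},
\[b(g)=\pi(x)^{-1}\big(F(y)-F(x)\big)+\pi(x)^{-1}\big(P_n^Nb(y)-P_n^Nb(x)\big).\]
Define $h$ on $\Theta_n$ by
\[h(z)=h_{w_g}(x^{-1}z)=\ip{\pi(x)^{-1}(b(z)-b(x))}{w_g}.\]
The value of $w_g$ on the last term in the formula for $b(g)$ is $P_n^Nh(y)-P_n^Nh(x)$. Left translation preserves the Cayley graph, so $\nor{\nabla h}_q\leq\nor{\nabla h_{w_g}}_q$, whatever the point $x$. By \eqref{eq:flat}, that value has modulus at most $\delta$. Therefore
\[\nor{b(x^{-1}y)}\leq\nor{F(x)}+\nor{F(y)}+2\delta.\]

Take $L^t$ norms for the probability measure $P_n^r(x,y)/\abs{\Theta_n}$ on $\Theta_n\times\Theta_n$. It is carried by the pairs with $x^{-1}y\in B_r$, and both of its marginals are uniform. Letting $n\to\omega$ and using \eqref{eq:mu}, we obtain
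\[\nor{b}_{L^t(\mu_r)}\leq2\lim_{n\to\omega}\nor{b-P_n^Nb}_{t,n}+2\delta.\]
As $\delta$ was arbitrary, the theorem follows.
\end{proof}

It remains to bound $b-P_n^Nb$. For $x\in\Theta_n$ let $T_n(x)=\{s\in S:xs\in\Theta_n\}$. To a family $u=(u_T)_{T\subset S}$ of vectors in $E$ we associate the function
\[G_u(x)=\pi(x)u_{T_n(x)}\qquad(x\in\Theta_n).\]
It depends linearly on $u$, and $\nor{G_u}_{t,n}\leq\max_T\nor{u_T}$ for all $n$. Put $v_T=-\frac1{2d}\sum_{s\in T}b(s)$, so that $\nor{v_T}\leq m/2$. By \eqref{eq:cocycle},
\begin{equation}\label{eq:telescope}
(1-P_n)b=G_v,\qquad b-P_n^Nb=\sum_{j=0}^{N-1}P_n^jG_v.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
We use the measures \eqref{eq:mu}. The bound on cosets is Lemma \ref{lem:cosets}. In cases (a) and (c) we may replace $p$ by $p^*$, and so assume that $p\geq2$.

\smallskip
\textit{Case} (a). By Lemma \ref{lem:tensor}(1), every vector of the dense subspace $\HH_0$ defines a Dirichlet functional. Hence Theorem \ref{thm:general} applies.

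Consider $P_n$ on the Hilbert space of $\HH$-valued functions with the norm $\nor{\cdot}_{2,n}$. Let $\nu_u$ be the weak$^*$ limit along $\omega$ of its spectral measures at the vector $G_u$; this is a finite positive measure on $[0,1]$. We claim that $\nu_u$ is supported in $[0,\theta]$. As in \cite{CHH}, decay on a dense subspace will be enough.

Suppose first that all $u_T$ lie in $\HH_0$. Then $\psi(g)=\max_{T,T'}\abs{\ip{\pi(g)u_T}{u_{T'}}}$ is in $\ell^p(\G)$. For $n\geq\abs{B_j}$, H\"older's inequality and Lemma \ref{lem:decay} give
\[\ip{P_n^jG_u}{G_u}\leq\frac1{\abs{\Theta_n}}\sum_{x,y}P_n^j(x,y)\,\psi(x^{-1}y)\leq\theta^j\nor{\psi}_p.\]
Thus $\int\lambda^j\,d\nu_u(\lambda)\leq\theta^j\nor{\psi}_p$ for every $j$, which forces $\nu_u((\theta,1])=0$.

The spectral measures of a self-adjoint operator at two vectors $G$ and $G'$ differ in norm by at most $\nor{G-G'}(\nor{G}+\nor{G'})$. So $u\mapsto\nu_u$ is norm continuous, and the claim holds for every $u$, in particular for $u=v$.

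Let $\sigma_N(\lambda)=\sum_{j<N}\lambda^j$. The graph $\Theta_n$ has at most $d\abs{\Theta_n}/2$ edges, so \eqref{eq:telescope} and the vector-valued form of \eqref{eq:dirichlet} give
\[\ip{\sigma_N(P_n)G_v}{G_v}=\ip{(1-P_n^N)(1-P_n)b}{b}\leq\ip{(1-P_n)b}{b}\leq\frac{m^2}{4}.\]
Since $\sigma_N\leq(1-\theta)^{-1}$ on $[0,\theta]$, it follows that
\[\lim_{n\to\omega}\nor{b-P_n^Nb}_{2,n}^2=\int\sigma_N^2\,d\nu_v\leq\frac1{1-\theta}\int\sigma_N\,d\nu_v\leq\frac{m^2}{4(1-\theta)}.\]
Theorem \ref{thm:general} with $t=2$ gives the stated bound.

\smallskip
\textit{Case} (b). If $w:\G\to Z^*$ is finitely supported, then
\[\ip{\pi(x)b(s)}{w}=\sum_{z}\ip{b(s)(x^{-1}z)}{w(z)}\]
is a finite sum of $\ell^p$ functions of $x$. Such functionals are therefore Dirichlet, and they compute the norm of $\ell^p(\G;Z)$. Again Theorem \ref{thm:general} applies.

Suppose that all $u_T$ are supported in a finite set $D\subset\G$. For $z\in\G$, the scalar function $f_z(x)=\nor{G_u(x)(z)}_Z$ on $\Theta_n$ is supported in $zD^{-1}$. As $P_n$ has non-negative entries, $\nor{(P_n^jG_u)(x)(z)}_Z\leq P_n^jf_z(x)$. For $n\geq\abs{D}\abs{B_j}$, Lemma \ref{lem:decay} gives
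\[\sum_x\nor{P_n^jG_u(x)}^p\leq\sum_z\nor{P_n^jf_z}_p^p\leq\theta^{jp}\sum_z\nor{f_z}_p^p=\theta^{jp}\sum_x\nor{G_u(x)}^p.\]
Hence
\[\lim_{n\to\omega}\nor{P_n^jG_u}_{p,n}\leq\theta^j\max_T\nor{u_T}.\]
Both sides are continuous in $u$, so this holds for every $u$. By \eqref{eq:telescope},
\[\lim_{n\to\omega}\nor{b-P_n^Nb}_{p,n}\leq\frac{m}{2(1-\theta)},\]
and we apply Theorem \ref{thm:general} with $t=p$.

\smallskip
\textit{Case} (c). Here every functional is Dirichlet. If $\nor{w}\leq1$, then
\[\abs{\ip{G_v(y)}{w}}\leq\frac1{2d}\sum_{s\in S}\abs{\ip{\pi(y)b(s)}{w}},\]
so the function $y\mapsto\ip{G_v(y)}{w}$ has $\ell^p$ norm at most $K/2$. By H\"older's inequality and Lemma \ref{lem:decay}, $\nor{P_n^jG_v(x)}\leq\theta^jK/2$ for all $x\in\Theta_n$ once $n\geq\abs{B_j}$. Then \eqref{eq:telescope} and Theorem \ref{thm:general} give $\nor{b}_{L^t(\mu_r)}\leq K/(1-\theta)$ for every $t<\infty$. Let $t\to\infty$.
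\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
A proper cocycle satisfies the covering hypothesis with the trivial subgroup, so for exactness it suffices to prove the last assertion.

All hypotheses pass to a subgroup $\Lambda<\G$. For (b), use the identification $\ell^p(\G;Z)\cong\ell^p(\Lambda;\ell^p(\Lambda\backslash\G;Z))$. For the covering hypothesis, note that $\Lambda\cap gH$ is either empty or a coset of $\Lambda\cap H$. We may therefore assume that $\G$ is finitely generated.

Suppose that $\G$ is not exact. By Theorem \ref{thm:main2} and Markov's inequality there is $R$ such that $\mu_r(\{g:\nor{b(g)}\leq R\})\geq1/2$ for all $r$. If this set is covered by $L$ cosets of exact subgroups, then its $\mu_r$-measure is at most $L\rho^r$. For large $r$ this is a contradiction.

Now let $b$ be proper. We construct the map $\eta$ of Definition \ref{def:biexact}. For all but finitely many $g$ we can put $\xi(g)=b(g)/\nor{b(g)}$. Since $b(sgt)=b(s)+\pi(s)b(g)+\pi(sg)b(t)$, we have
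\[\nor{\xi(sgt)-\pi(s)\xi(g)}\leq\frac{2(\nor{b(s)}+\nor{b(t)})}{\nor{b(g)}}\longrightarrow0\qquad(g\to\infty).\]
In case (b), set $\eta(g)(z)=\nor{\xi(g)(z)}_Z^p$, and define $\eta$ arbitrarily at the exceptional points. The map $\xi\mapsto\nor{\xi(\cdot)}_Z^p$ from the unit sphere of $\ell^p(\G;Z)$ to $\operatorname{Prob}(\G)$ is equivariant, and it is $2p$-Lipschitz by H\"older's inequality. So $\eta$ has the required property.

In case (a), take an integer $k\geq p$. By Lemma \ref{lem:tensor}(2), $\pi^{\otimes k}$ embeds into $\ell^2(\G;Z)$ for some Hilbert space $Z$. The map $\xi\mapsto\xi^{\otimes k}$ is equivariant and $k$-Lipschitz on the unit sphere, so the same construction applies to $\xi(g)^{\otimes k}$.
\end{proof}

\begin{rem}
Case (c) has an intrinsic form. For finitely generated $\G$, let $D^p$ be the reflexive Banach space of functions $h$ on $\G$, modulo constants, with the norm $\nor{\nabla h}_p$. The functionals $b(g):h\mapsto h(g)-h(e)$ form a cocycle into $(D^p)^*$ which satisfies (c). Hence $\G$ is exact whenever
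\[\sup\{\abs{h(g)-h(e)}:\nor{\nabla h}_p\leq1\}\longrightarrow\infty\qquad(g\to\infty)\]
for some $1<p<\infty$. For $p=2$ the left side is the square root of the free effective resistance, and this special case can also be read off from \cite{AALG} and \cite{Elek}.
\end{rem}

\begin{rem}
We do not settle the corresponding problem for all tempered representations, that is, for groups with the property strong (HH) of Ozawa and Popa \cite{OP}. A tempered representation need not be an $\ell^p$ representation for any $p$, and it may provide no non-zero Dirichlet functionals.
\end{rem}

\end{document}
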